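\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\title{The Baker--Gammel--Wills Conjecture\\ for Meromorphic Functions of Finite Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Baker--Gammel--Wills conjecture for all entire and meromorphic functions of finite order: a subsequence of the diagonal Pad\'e approximants converges locally uniformly away from the poles of the function. The subsequence is given explicitly in terms of Hankel determinants. The result extends to much faster growth and to finitely many essential singularities. The proof uses the $\tau$-functions of the Toda lattice as coordinates on an isospectral manifold.
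\end{abstract}

\noindent\textit{Key words:} Pad\'e approximants; spurious poles; orthogonal polynomials; complex Jacobi matrices; Toda lattice

\noindent\textit{2020 Mathematics Subject Classification:} 41A21; 30E10; 42C05; 37K10

\section{Introduction}

The diagonal Pad\'e approximants $[n/n]=p_n/q_n$ of a power series $f(z)=\sum_{k\ge0}c_kz^k$, defined by
\begin{gather*}
q_n(z)f(z)-p_n(z)=O\big(z^{2n+1}\big),\qquad \deg p_n,\ \deg q_n\le n,\qquad q_n\not\equiv0,
\end{gather*}
are a standard tool of analytic continuation. If $f$ is meromorphic in the plane, they converge to $f$ in measure and in capacity, by the theorems of Nuttall~\cite{Nuttall} and Pommerenke~\cite{Pommerenke}. Uniform convergence is obstructed by \textit{spurious poles}, which correspond to no singularity of~$f$. Because of them the full sequence may diverge at every $z\ne0$ even when $f$ is entire~\cite{Wallin}.

In 1961 Baker, Gammel and Wills~\cite{BGW} conjectured that a \textit{subsequence} always converges. In its usual form, the conjecture says that if $f$ is meromorphic in a disc centered at the origin, then a subsequence of $\{[n/n]\}$ converges uniformly on the compact subsets of the disc that contain no pole of~$f$. It was disproved by Lubinsky~\cite{Lub03}, and for holomorphic algebraic functions by Buslaev~\cite{Buslaev}. Neither counterexample is meromorphic in the plane, and the case of entire functions is among the problems left open; see the survey~\cite{Lub14}. Positive results are known for generating functions of totally positive sequences~\cite{AE}, for entire functions whose coefficients decay very fast or are suitably irregular~\cite{Lub85}, and for most entire functions in the sense of category~\cite{Lub19}. To our knowledge, the question has been open even for entire functions of exponential type.

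In this paper we settle the conjecture for all meromorphic functions of finite order. Our starting point is the orthogonal polynomial approach to the Toda lattice, as presented by Aptekarev, Derevyagin, Miki and Van Assche~\cite{ADMV}; see also~\cite{Moser,SZ}. In this approach one deforms a moment functional and follows the orthogonal polynomials by means of $\tau$-functions. We put $x=1/z$ and $\mu_k=c_{k+1}$, so that
\begin{gather}\label{g}
g(x):=f(1/x)-f(0)=\sum_{k\ge0}\frac{\mu_k}{x^{k+1}},\qquad \cL\big[x^k\big]=\mu_k,\qquad
\tau_n=\det(\mu_{i+j})_{i,j=0}^{n-1},\qquad \tau_0=1.
\end{gather}
If $\tau_n\ne0$, there is a unique monic polynomial $P_n$ of degree $n$ orthogonal with respect to~$\cL$. It is the denominator of $[n/n](1/x)$. Given $\theta>0$, we call the index $n$ \textit{$\theta$-central} if
\begin{gather}\label{central}
|\tau_j|\,\theta^{-j^2}\le|\tau_n|\,\theta^{-n^2}\qquad\text{for all } j\ge0.
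\end{gather}
The case $j=0$ shows that $\tau_n\ne0$. An index is \textit{central} if it is $\theta$-central for some~$\theta$.

In the main result, $T(r,f)$ denotes the Nevanlinna characteristic. We exclude rational functions, for which $[n/n]=f$ when $n$ is large.

\begin{Theorem}\label{T1}
Let $f$ be meromorphic in $\C$, holomorphic at $0$, and not rational. Suppose that
\begin{gather}\label{growth}
\liminf_{r\to\infty}\frac{\log T(r,f)}{r/\log r}=0.
\end{gather}
Then there is an infinite set $\Lambda$ of indices such that
\begin{gather}\label{conv}
\lim_{n\to\infty,\ n\in\Lambda}\ \max_{z\in K}\big|f(z)-[n/n](z)\big|^{1/n}=0
\end{gather}
for every compact set $K$ on which $f$ is holomorphic. If the lower limit in~\eqref{growth} is a limit, in particular if $f$ has finite order, then one can take for $\Lambda$ the set of all central indices.
\end{Theorem}

\begin{Remark}
Finite order means that $\log T(r,f)=O(\log r)$, which is far more restrictive than~\eqref{growth}. For instance, the theorem covers every entire function with $|f(z)|\le C\exp\exp(|z|^\alpha)$ for some $\alpha<1$. No assumption is made on the signs or the regularity of the coefficients. We do not decide the conjecture for entire functions that grow too fast for~\eqref{growth}.
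\end{Remark}

\begin{Remark}
Condition~\eqref{central} is modeled on the central index of Wiman--Valiron theory. The closest earlier result is that of Lubinsky~\cite{Lub85}, where the subsequence is selected by a condition on the Taylor coefficients. Here the selection is made from the Hankel determinants, and the maximal term need not dominate its neighbors by any margin.
\end{Remark}

The proof also applies to several essential singularities, a setting in which convergence outside exceptional sets was studied in~\cite{Edrei,Pommerenke}. Let $f(1/x)$ be meromorphic on the Riemann sphere outside a set $Z\subset\C$ of $q$ points. Near each $\zeta\in Z$ write
\begin{gather}\label{local}
f(1/x)=h_\zeta(x)F_\zeta\left(\frac1{x-\zeta}\right),
\end{gather}
where $F_\zeta$ is meromorphic in $\C$ and $h_\zeta$ is holomorphic and nonzero at~$\zeta$. This is always possible, by the Weierstrass theorem and the Laurent expansion of a logarithm. Put $T(r)=1+\sum_{\zeta\in Z}T(r,F_\zeta)$.

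\begin{Theorem}\label{T2}
Let such a function $f$ be holomorphic at $0$ and not rational. Then the conclusions of Theorem~\ref{T1} hold with~\eqref{growth} replaced by
\begin{gather}\label{growth2}
\liminf_{r\to\infty}\frac{\log T(r)}{r^{1/q}/\log r}=0.
\end{gather}
\end{Theorem}

Theorem~\ref{T1} is the case $Z=\{0\}$, $F_0=f$. Both theorems rest on the following statement about rational functions, whose main feature is the logarithmic dependence on the degree.

\begin{Theorem}\label{T3}
Let $g=B/D$, where $D$ is a monic polynomial of degree $N\ge2$ with all zeros in $|x|\le\rho$, and $\deg B<N$. Let $0<\theta\le\rho/3$ and let $n$ be a $\theta$-central index of~$g$. Then every zero of $P_n$ lies within the distance
\begin{gather}\label{Delta}
\Delta=C_0\,\theta\,\log N\,\log\big(\rho/\theta+\log N\big)
\end{gather}
of a zero of $D$. Here $C_0$ is an absolute constant.
\end{Theorem}

Theorem~\ref{T3} is proved in Section~\ref{sec:2}. A bilinear identity for the Christoffel and Geronimus transformations turns the statement $P_n(x)\ne0$ into an upper bound for a polynomial in the moments (Subsection~\ref{subsec:2.1}). We then deform $g$ with $D$ fixed. By the maximum principle, the worst case occurs when equality holds in~\eqref{central} for $1\le j\le N$ (Subsection~\ref{subsec:2.2}). This case corresponds to a Jacobi matrix with small off-diagonal entries, which is treated in Subsection~\ref{subsec:2.3}. The example in Subsection~\ref{subsec:2.5} shows that the factor $\log N$ in~\eqref{Delta} is necessary. In Section~\ref{sec:3} we pass from rational to meromorphic functions and prove Theorem~\ref{T2}.

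\section{The isospectral manifold of the finite Toda lattice}\label{sec:2}

\subsection{Preliminaries}\label{subsec:2.1}

With the notation~\eqref{g}, set $U_0=1$ and
\begin{gather*}
U_n(x)=\begin{vmatrix}
\mu_0&\mu_1&\cdots&\mu_n\\
\vdots&\vdots&&\vdots\\
\mu_{n-1}&\mu_n&\cdots&\mu_{2n-1}\\
1&x&\cdots&x^n
\end{vmatrix}=\tau_nx^n+\cdots .
\end{gather*}
Let $V_n$ be the function $U_ng$ minus its polynomial part at infinity. Since $\cL[x^kU_n]=0$ for $k<n$ and $\cL[x^nU_n]=\tau_{n+1}$, we have
\begin{gather*}
V_n(x)=\tau_{n+1}x^{-n-1}+O\big(x^{-n-2}\big).
\end{gather*}
The functions $U_n(x)$ and $V_{n-1}(x)$ are the $n$-th $\tau$-functions of the Christoffel and Geronimus transformations of $\cL$ at the point~$x$; compare~\cite[Section~3]{ADMV}. We need only the bilinear identity
\begin{gather}\label{bilinear}
U_n(x)V_{n-1}(x)=\tau_n^2+U_{n-1}(x)V_n(x),\qquad n\ge1.
\end{gather}
To check it, note that $g$ cancels from $U_nV_{n-1}-U_{n-1}V_n$. This expression is therefore a polynomial, and it tends to $\tau_n^2$ at infinity.

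If $\tau_n\ne0$, we put $P_n=U_n/\tau_n$ and $R_n=V_n/\tau_n$. Then $R_n/P_n=O\big(x^{-2n-1}\big)$, so that
\begin{gather}\label{error}
f(1/x)-[n/n](1/x)=\frac{R_n(x)}{P_n(x)}.
\end{gather}

Now fix a monic polynomial $D$ of degree $N\ge2$. Let $\cM_D$ be the set of functions $g=B/D$ with $\deg B<N$ or, equivalently, of functionals $\cL$ that vanish on all multiples of~$D$. This set is invariant under the Toda flows, which multiply $\cL$ by $e^{-tx}$ or by $x-\lambda$. It is a vector space with coordinates $\mu_0,\dots,\mu_{N-1}$. Each $\tau_j$ is a polynomial on $\cM_D$, and so are $U_j(x)$ and $V_j(x)$ for any fixed $x$ with $D(x)\ne0$.

Suppose that $g\in\cM_D$ and $\tau_1\cdots\tau_N\ne0$. Then $P_N=D$, $R_N=0$, and
\begin{gather}\label{rec}
P_{j+1}=(x-b_j)P_j-a_jP_{j-1},\qquad a_j=\frac{\tau_{j+1}\tau_{j-1}}{\tau_j^2},\qquad 1\le j<N,
\end{gather}
with $P_1=x-b_0$. Thus $D$ is the characteristic polynomial of the tridiagonal matrix $J$ with diagonal $b_0,\dots,b_{N-1}$, subdiagonal $a_1,\dots,a_{N-1}$, and ones on the superdiagonal. Define the finite continued fractions $m_n^\pm$ by
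\begin{gather*}
m_{n+1}^-=\frac1{x-b_n-a_nm_n^-},\qquad m_n^+=\frac1{x-b_n-a_{n+1}m_{n+1}^+},\qquad m_0^-=m_N^+=0,
\end{gather*}
where $a_0=a_N=0$. The diagonal entries of the resolvent are
\begin{gather}\label{green}
\big((x-J)^{-1}\big)_{nn}=\frac1{x-b_n-a_nm_n^--a_{n+1}m_{n+1}^+},\qquad 0\le n<N.
\end{gather}
The functions $R_j$ also satisfy~\eqref{rec}. Hence $P_{n-1}/P_n=m_n^-$ and $R_n/R_{n-1}=a_nm_n^+$, and~\eqref{bilinear} gives
\begin{gather}\label{E}
E_n:=\frac{U_{n-1}V_n}{\tau_n^2}=\frac{a_nm_n^-m_n^+}{1-a_nm_n^-m_n^+},\qquad 1\le n<N.
\end{gather}
The first expression shows that $E_n$ vanishes at infinity and has no poles other than the zeros of~$D$.

\subsection{The $\tau$-functions as coordinates}\label{subsec:2.2}

The next statement is an instance of the classical maximum principle for analytic polyhedra.

\begin{Lemma}\label{max}
Let $t_1,\dots,t_N>0$ and let $\Phi$ be a polynomial on $\cM_D$. The set
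\begin{gather*}
\Pi=\{g\in\cM_D\colon |\tau_j|\le t_j,\ 1\le j\le N\}
\end{gather*}
is compact, and $|\Phi|$ attains its maximum over $\Pi$ at a point where $|\tau_j|=t_j$ for all $1\le j\le N$.
\end{Lemma}

\begin{proof}
If $\mu_k$ is the first nonzero moment, then $\tau_{k+1}=\pm\mu_k^{k+1}$. So $\tau_1,\dots,\tau_N$ vanish simultaneously only at $g=0$. The function $\max_{1\le j\le N}|\tau_j|^{1/j}$ is therefore continuous, homogeneous of degree one, and positive for $g\ne0$. It follows that $\Pi$ is compact. It also follows that the fibers of the map $(\tau_1,\dots,\tau_N)$ are compact algebraic subsets of $\C^N$, and hence finite.

Among the points of $\Pi$ where $|\Phi|$ is maximal, choose a point $g^*$ with the largest value of $\sum_{j=1}^N|\tau_j|$. Suppose that $|\tau_k(g^*)|<t_k$ for some~$k$. The $N-1$ equations $\tau_j=\tau_j(g^*)$, $j\ne k$, define an algebraic set of dimension at least one at~$g^*$. This set contains a nonconstant holomorphic disc centered at~$g^*$, and after shrinking the disc we may assume that it lies in~$\Pi$. By the maximum principle, $\Phi$ is constant on the disc. On the other hand, $\tau_k$ is not constant on it, because the fibers are finite. So $|\tau_k|$ exceeds $|\tau_k(g^*)|$ somewhere on the disc, contrary to the choice of~$g^*$.
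\end{proof}

\subsection{Jacobi matrices with small off-diagonal entries}\label{subsec:2.3}

Cartan's lemma~\cite[Lecture~11]{Levin} states that for $H>0$ a monic polynomial $v$ of degree $k\ge1$ satisfies $|v(x)|\ge(H/e)^k$ outside a finite union of discs whose radii add up to at most~$2H$. It is the usual tool in proofs of convergence in measure~\cite{Nuttall}. Here we apply it to a sparse sequence of convergents of a continued fraction.

\begin{Lemma}\label{cf}
Let $X\ge3$, $N\ge2$, $1\le\ell\le N$, and
\begin{gather*}
m(x)=\cfrac{1}{x-\beta_0-\cfrac{\alpha_1}{x-\beta_1-\cdots-\cfrac{\alpha_{\ell-1}}{x-\beta_{\ell-1}}}}\,,\qquad |\alpha_j|\le1,\qquad|\beta_j|\le X.
\end{gather*}
Then $|m(x)|\le1/3$ for $|x|\le X$, outside a finite union of discs whose radii add up to at most $150\log N\log X$.
\end{Lemma}

\begin{proof}
Let $u_k/v_k$ be the convergents, with $u_0=0$, $v_0=1$, and $v_k$ monic of degree~$k$. For $k<l$,
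\begin{gather}\label{diff}
\frac{u_l}{v_l}-\frac{u_k}{v_k}=\frac{\alpha_1\cdots\alpha_k\,w_{k,l}}{v_kv_l},
\end{gather}
where $w_{k,l}$ is the characteristic polynomial of the tridiagonal block with diagonal $\beta_{k+1},\dots,\beta_{l-1}$, and $w_{k,k+1}=1$. Indeed, $u_lv_k-u_kv_l$ satisfies the three-term recurrence in~$l$, vanishes for $l=k$, and equals $\alpha_1\cdots\alpha_k$ for $l=k+1$. The eigenvalues of the block have modulus at most $X+2$. Hence, with $\lambda=2\log X$,
\begin{gather}\label{w}
|w_{k,l}(x)|\le(2X+2)^{l-k-1}\le e^{\lambda(l-k-1)},\qquad|x|\le X.
\end{gather}

Define $0=k_0<k_1<\dots<k_I=\ell$ by
\begin{gather*}
k_{i+1}=\min\big(\ell,\ k_i+1+\lfloor k_i/\lambda\rfloor\big).
\end{gather*}
Then $k_1=1$, and $k_{i+1}\ge(1+1/\lambda)k_i$ except possibly at the last step. So $I\le2+2\lambda\log N$. By Cartan's lemma with $H=4e$, the inequalities $|v_{k_i}(x)|\ge4^{k_i}$ hold for all $i$ outside discs whose radii add up to at most
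\begin{gather*}
8e(2+4\log N\log X)\le150\log N\log X.
\end{gather*}
At the remaining points of $|x|\le X$, relations \eqref{diff} and \eqref{w} give
\begin{gather*}
|m(x)|\le\sum_{i<I}\frac{e^{k_i}}{4^{2k_i+1}}\le\frac{1}{4(1-e/16)}<\frac13.\qedhere
\end{gather*}
\end{proof}

\begin{Proposition}\label{jacobi}
Let $D$, $\rho$, $\theta$ and $\Delta$ be as in Theorem~\ref{T3}, with $C_0$ a sufficiently large absolute constant. Suppose that $g\in\cM_D$, $\tau_1\cdots\tau_N\ne0$, and $|a_j|\le\theta^2$ for $1\le j<N$. Then
\begin{gather*}
|E_n(x_0)|\le\frac18,\qquad 1\le n<N,
\end{gather*}
at every point $x_0$ whose distance from the zeros of $D$ exceeds~$\Delta$.
\end{Proposition}

\begin{proof}
Dividing $x$, $b_j$ and $\rho$ by $\theta$, and $a_j$ by $\theta^2$, does not change the right-hand side of~\eqref{E}. So we may assume that $\theta=1$ and $\rho\ge3$. Put
\begin{gather*}
b=\max_j|b_j|,\qquad X=\max\big(2b,\ 2\rho,\ (4880\log N)^2\big),\qquad d=610\log N\log X.
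\end{gather*}
Since $\log X\le\sqrt X$, we have $d\le X/8$.

Consider any two of the fractions $m_j^\pm$ and any point $x_0$ with $|x_0|\le3X/4$. The radii $r$ for which the circle $|x-x_0|=r$ meets one of the exceptional discs of Lemma~\ref{cf} form a set of measure at most $600\log N\log X<d-2$. Consequently,
\begin{gather}\label{circle}
\text{both fractions have modulus at most $1/3$ on some circle } |x-x_0|=r,\quad 2\le r\le d.
\end{gather}

We first bound the diagonal of~$J$. Apply~\eqref{circle} to $m_n^-$, $m_{n+1}^+$ and $x_0=b_n$. On the resulting circle, \eqref{green} gives
\begin{gather*}
\Big|(x-b_n)\big((x-J)^{-1}\big)_{nn}-1\Big|\le\frac{2/3}{2-2/3}=\frac12.
\end{gather*}
Therefore the integral of $\big((x-J)^{-1}\big)_{nn}$ over the circle is not zero, and the closed disc bounded by it contains an eigenvalue of~$J$. Thus $b\le\rho+d\le\rho+X/8$. If $X=2b$, this implies $X\le3\rho$. In every case $X\le3\rho+(4880\log N)^2$, so that $d\le\Delta$ for a suitable absolute constant~$C_0$.

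Now let $x_0$ be at distance greater than $d$ from the zeros of~$D$. If $|x_0|\le3X/4$, apply~\eqref{circle} to $m_n^-$ and $m_n^+$. By~\eqref{E}, $|E_n|\le1/8$ on the circle. Since $E_n$ is holomorphic in the closed disc, $|E_n(x_0)|\le1/8$. This applies in particular to all points with $|x_0|=3X/4$, because their distance from the zeros of $D$ is at least $X/4$. The maximum principle in the exterior of that circle gives the bound for $|x_0|>3X/4$.
\end{proof}

\subsection{The zeros at a central index}\label{subsec:2.4}

We now give the \textit{proof of Theorem}~\ref{T3}. Since $\tau_j=0$ for $j>N$, we have $n\le N$. The cases $n=0$ and $n=N$ are trivial, as $P_0=1$ and $P_N=D$. For $1\le n<N$ put
\begin{gather*}
\gamma=|\tau_n|\,\theta^{-n^2}\ge1,\qquad t_j=\gamma\,\theta^{j^2},\qquad 1\le j\le N.
\end{gather*}
By~\eqref{central}, $g$ belongs to the set $\Pi$ of Lemma~\ref{max}, and $|\tau_n|=t_n$.

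Fix a point $x_0$ at distance greater than $\Delta$ from the zeros of~$D$, and consider the polynomial $\Phi=U_{n-1}(x_0)V_n(x_0)$ on $\cM_D$. By Lemma~\ref{max}, there is $g^*\in\cM_D$ with $|\Phi(g)|\le|\Phi(g^*)|$ and $|\tau_j(g^*)|=t_j$ for $1\le j\le N$. According to~\eqref{rec}, the recurrence coefficients of $g^*$ satisfy
\begin{gather*}
|a_1|=\theta^2/\gamma\le\theta^2,\qquad|a_j|=\theta^2,\qquad 2\le j<N.
\end{gather*}
Proposition~\ref{jacobi}, applied to $g^*$, yields
\begin{gather*}
|\Phi(g)|\le|\Phi(g^*)|\le\tfrac18t_n^2=\tfrac18|\tau_n(g)|^2.
\end{gather*}
The identity~\eqref{bilinear} for $g$ now shows that $U_n(x_0)V_{n-1}(x_0)\ne0$. Since $V_{n-1}(x_0)$ is finite, $P_n(x_0)\ne0$. This proves Theorem~\ref{T3}.

\subsection{Example}\label{subsec:2.5}

We use Runge's method of moving a pole to show that~\eqref{Delta} is nearly sharp. Let $S\ge1$, $N=2^S$ and $D=x^N$. Define functionals by $\cL_0[p]=p(S)$ and
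\begin{gather*}
\cL_s[p]=\cL_{s-1}\big[p\bmod(x-S+s)^{2^s}\big],\qquad 1\le s\le S.
\end{gather*}
By the binomial theorem, the numbers $M_s=\max_k\big|\cL_s\big[(x-S+s)^k\big]\big|$ satisfy $M_s\le2^{2^s}M_{s-1}$. As $M_0=1$, we get $M_s\le4^{2^s}$.

The functional $\cL_S$ belongs to $\cM_D$ and agrees with $\cL_s$ in degrees less than $2^s$. It has $\mu_0=1$ and $\mu_1=S$. For $1\le j\le N$, take the least $s$ with $2^s\ge\min(2j,N)$. Then $2^s<4j$ and $\tau_j(\cL_S)=\tau_j(\cL_s)$. Computing this determinant in the basis $(x-S+s)^k$, we find
\begin{gather*}
|\tau_j(\cL_S)|\le j!\,4^{4j^2}\le\theta^{j^2},\qquad\theta=2^9.
\end{gather*}
Lemma~\ref{max} with $\Phi=\mu_1$ gives an element of $\cM_D$ with $|\mu_1|\ge S$ and $|\tau_j|=\theta^{j^2}$ for $0\le j\le N$. For this element the index $1$ is $\theta$-central, and the zero $\mu_1/\mu_0$ of $P_1$ has modulus at least
\begin{gather*}
S/\theta=2^{-18}\,\theta\log_2N.
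\end{gather*}
Theorem~\ref{T3} with $\rho=3\theta$ gives the upper bound $O(\theta\log N\log\log N)$.

\section{The Pad\'e approximants of meromorphic functions}\label{sec:3}

Throughout this section $f$ is as in Theorem~\ref{T2}. Let $\Sigma$ be the compact set consisting of $Z$ and the poles of~$g$. Fix $A\ge3$ such that $\Sigma$ lies in $|x|\le A-1$, and write $\|p\|=\max_{|x|\le A}|p(x)|$. There is a constant $M\ge1$ such that, for every polynomial $p$,
\begin{gather}\label{contour}
\cL[p]=\frac1{2\pi i}\oint_{|x|=A}p(x)g(x)\,dx,\qquad|\cL[p]|\le M\|p\|.
\end{gather}
Let $\Gamma_R$ be the union of the positively oriented circles $|x-\zeta|=1/R$, $\zeta\in Z$. The letters $C$ and $C_1$ denote positive constants that depend only on $f$, $A$ and the representations~\eqref{local}. The value of $C$ may change from line to line.

\subsection{A Christoffel transformation that removes the poles}\label{subsec:3.1}

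\begin{Lemma}\label{omega}
For every sufficiently large $R$ there is a monic polynomial $\omega$ of degree $s$, with all zeros in $\Sigma$ and $1\le s\le C\,T(4R)\log R$, such that $\omega g$ has no finite poles on or outside $\Gamma_R$ and
\begin{gather}\label{small}
|\omega|\le\kappa^s,\qquad|\omega g|\le\kappa^s\qquad\text{on }\Gamma_R,\qquad\text{where }\kappa=C_1R^{-1/q}.
\end{gather}
\end{Lemma}

\begin{proof}
Fix $0<r_0\le1$ such that the discs $|x-\zeta|\le r_0$ are disjoint and~\eqref{local} holds on each of them with $h_\zeta$ holomorphic and zero-free. Let $R\ge3/r_0$ and write $T=T(4R)\ge1$. Let $\sigma$ be the monic polynomial whose zeros, with multiplicity, are the poles of $g$ at distance greater than $1/(2R)$ from~$Z$. The function $F_\zeta$ has at most $T/\log2$ poles in $|w|<2R$, so $\nu:=\deg\sigma\le CT$.

Let $|x-\zeta|=1/R$ and $w=1/(x-\zeta)$. The Poisson--Jensen formula in the disc of radius $2R$ gives
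\begin{gather*}
|F_\zeta(w)|\le e^{3T}\prod_{|w_i|<2R}\frac{3R}{|w-w_i|},
\end{gather*}
where $w_i$ runs over the poles of $F_\zeta$. There is a bounded number of poles with $|w_i|<1/r_0$, and each contributes a factor at most~$6$. Every other $w_i$ corresponds to a zero $x_i=\zeta+1/w_i$ of~$\sigma$, and
\begin{gather*}
|x-x_i|=\frac{|w-w_i|}{R|w_i|}\le\frac{|w-w_i|}{R}.
\end{gather*}
Each linear factor of $\sigma$ has modulus at most $2A$ on~$\Gamma_R$. It follows that $|\sigma|$ and $|\sigma g|$ are at most $e^{CT}$ on~$\Gamma_R$.

Now take
\begin{gather*}
\omega(x)=\sigma(x)\prod_{\zeta\in Z}(x-\zeta)^t,\qquad t=\lceil T\log R\rceil,\qquad s=\nu+qt.
\end{gather*}
On $\Gamma_R$, both $|\omega|$ and $|\omega g|$ are at most $e^{CT}(C/R)^t$. Since $T\le t\le s$ and
\begin{gather*}
R^{-t}=R^{-s/q}R^{\nu/q}\le R^{-s/q}e^{Ct},
\end{gather*}
this gives~\eqref{small}.
\end{proof}

For $k\ge1$, the integral~\eqref{contour} for $\cL[\omega^kp]$ can be moved to~$\Gamma_R$. Hence, for large~$R$,
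\begin{gather}\label{Lomega}
\big|\cL\big[\omega^kp\big]\big|\le M\kappa^{ks}\|p\|,\qquad k\ge0.
\end{gather}

\subsection{Reduction to a finite lattice}\label{subsec:3.2}

\begin{Proposition}\label{reduction}
Let $R$ be sufficiently large and $\theta=e\kappa=eC_1R^{-1/q}$. Then the set of $\theta$-central indices of $g$ is finite and nonempty. If $n$ is one of them, every zero of $P_n$ lies within the distance
\begin{gather}\label{DeltaR}
\Delta(R)=C_0\,\theta\log N\log\big(A/\theta+\log N\big)
\end{gather}
of $\Sigma$, where $N=N(R)$ is an integer with $2\le N\le C\,T(4R)\log^2R$.
\end{Proposition}

\begin{proof}
We may assume that $\theta\le1$. Take $\omega$ and $s$ from Lemma~\ref{omega}, and put
\begin{gather*}
H=5M\big(8A^2/\kappa^2\big)^s.
\end{gather*}
Let $N$ be the least multiple of $s$ with $N\ge4\log H$. It satisfies the stated bounds. Put $D=\omega^{N/s}$ and define $\widetilde\cL\in\cM_D$ by
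\begin{gather*}
\widetilde\cL[p]=\cL[p\bmod D].
\end{gather*}
If $\deg p<s$, then $\widetilde\cL[\omega^kp]$ equals either $\cL[\omega^kp]$ or~$0$. So $\widetilde\cL$ also satisfies~\eqref{Lomega} for such~$p$.

We estimate the Hankel determinants of both functionals in the monic basis
\begin{gather*}
e_i=\omega^kx^l,\qquad i=ks+l,\qquad 0\le l<s.
\end{gather*}
For $0\le l,l'<s$ write $x^{l+l'}=u\omega+v$ with $\deg u,\deg v<s$. For $|x|\le A$ we have
\begin{gather*}
u(x)=\frac1{2\pi i}\oint_{|y|=2A}\frac{y^{l+l'}\,dy}{\omega(y)(y-x)},
\end{gather*}
whence $\|u\|\le2(4A)^s$ and $\|v\|\le A^{2s}+(2A)^s\|u\|\le3\big(8A^2\big)^s$. Since $ks\ge i-s+1$, inequality~\eqref{Lomega} gives
\begin{gather*}
|\cL[e_ie_{i'}]|\le5M\big(8A^2\big)^s\kappa^{(k+k')s}\le H\kappa^{i+i'+1},\qquad i'=k's+l',
\end{gather*}
and the same bound holds for $\widetilde\cL$. For either functional, therefore, $|\tau_j|\le j!\,H^j\kappa^{j^2}$. Using $j\le e^{j/2}$, we obtain
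\begin{gather}\label{tail}
|\tau_j|\,\theta^{-j^2}\le\big(He^{-j/2}\big)^j<1=\tau_0,\qquad j>N/2.
\end{gather}

The moments of $\cL$ and $\widetilde\cL$ of order less than $N$ coincide. So the two functionals have the same $\tau_j$ and $U_j$ for $j\le N/2$. By~\eqref{tail}, their $\theta$-central indices exist, do not exceed $N/2$, and are the same. The corresponding polynomials $P_n$ coincide as well. It remains to apply Theorem~\ref{T3} to $\widetilde\cL$ with $\rho=A$, and to recall that the zeros of $D$ lie in~$\Sigma$.
\end{proof}

\subsection{Uniform convergence}\label{subsec:3.3}

We conclude with the \textit{proof of Theorem}~\ref{T2}. By~\eqref{growth2}, there is a sequence of radii $R\to\infty$ along which
\begin{gather*}
\log N\le\log T(4R)+2\log\log R+C=o\big(R^{1/q}/\log R\big).
\end{gather*}
Along this sequence the last factor in~\eqref{DeltaR} is $O(\log R)$, and hence $\Delta(R)\to0$. For each of these radii choose a $\theta$-central index, and let $\Lambda$ be the set of chosen indices.

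These indices tend to infinity. Indeed, $g$ is not rational, so by Kronecker's theorem $\tau_j\ne0$ for infinitely many~$j$. For each such $j$, the term $|\tau_j|\theta^{-j^2}$ exceeds all the preceding terms once $\theta$ is small. Proposition~\ref{reduction} therefore shows that
\begin{gather}\label{zeros}
\max\{\operatorname{dist}(x,\Sigma)\colon P_n(x)=0\}\to0,\qquad n\to\infty,\quad n\in\Lambda.
\end{gather}

If the lower limit in~\eqref{growth2} is a limit, then $\Delta(R)\to0$ as $R\to\infty$ without restriction, and $\theta=eC_1R^{-1/q}$ takes all small positive values. Moreover, if $n$ is $\theta$-central and $n'$ is $\theta'$-central with $\theta'<\theta$, then~\eqref{central} gives $(\theta/\theta')^{n'^2-n^2}\ge1$, that is, $n\le n'$. So for each $\theta_0>0$ only finitely many indices are $\theta$-central with $\theta\ge\theta_0$. In this case, therefore, \eqref{zeros} holds for the set of all central indices.

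It remains to deduce~\eqref{conv} from~\eqref{zeros}. Fix $0<\delta\le1$. Fix also a large $R\ge2/\delta$, now independent of~$n$, and take $\omega$, $s$, $\kappa$ from Lemma~\ref{omega}. Let $n\in\Lambda$ be so large that $k=\lfloor n/s\rfloor\ge1$ and all zeros of $P_n$ lie within $\delta/2$ of~$\Sigma$. The function $\omega^kR_n$ is holomorphic on and outside $\Gamma_R$ and vanishes at infinity. It differs from $\omega^kP_ng$ by a polynomial. Hence, for $x$ outside~$\Gamma_R$,
\begin{gather*}
\omega(x)^kR_n(x)=\frac1{2\pi i}\oint_{\Gamma_R}\frac{\omega(y)^kP_n(y)g(y)}{x-y}\,dy.
\end{gather*}
Let $\operatorname{dist}(x,\Sigma)\ge\delta$ and $y\in\Gamma_R$. Then
\begin{gather*}
|\omega(x)|\ge\delta^s,\qquad|P_n(x)|\ge(\delta/2)^n,\qquad|P_n(y)|\le(2A)^n,\qquad|x-y|\ge\delta/2.
\end{gather*}
Together with~\eqref{small}, these bounds give
\begin{gather*}
\left|\frac{R_n(x)}{P_n(x)}\right|\le q\left(\frac{4A}{\delta}\right)^n\left(\frac\kappa\delta\right)^{ks}.
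\end{gather*}
Since $ks/n\to1$, it follows from~\eqref{error} that
\begin{gather*}
\limsup_{n\to\infty,\ n\in\Lambda}\ \sup_{\operatorname{dist}(x,\Sigma)\ge\delta}\big|f(1/x)-[n/n](1/x)\big|^{1/n}\le\frac{4A\kappa}{\delta^2}.
\end{gather*}
The left-hand side does not depend on $R$, while $\kappa\to0$ as $R\to\infty$. So the left-hand side is zero. Finally, every compact set on which $f$ is holomorphic is mapped by $x=1/z$ to a set at positive distance from~$\Sigma$. This proves Theorem~\ref{T2}, and with it Theorem~\ref{T1}.

\begin{thebibliography}{99}

\bibitem{ADMV}
Aptekarev A.I., Derevyagin M., Miki H., Van Assche W., Multidimensional Toda lattices: continuous and discrete time, \textit{SIGMA} \textbf{12} (2016), 054, arXiv:1511.08098.

\bibitem{AE}
Arms R.J., Edrei A., The Pad\'e tables and continued fractions generated by totally positive sequences, in Mathematical Essays Dedicated to A.J.~Macintyre, Ohio University Press, Athens, Ohio, 1970, 1--21.

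\bibitem{BGW}
Baker G.A. Jr., Gammel J.L., Wills J.G., An investigation of the applicability of the Pad\'e approximant method, \textit{J.~Math. Anal. Appl.} \textbf{2} (1961), 405--418.

\bibitem{Buslaev}
Buslaev V.I., On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants, \textit{Sb. Math.} \textbf{193} (2002), 811--823.

\bibitem{Edrei}
Edrei A., The Pad\'e table of functions having a finite number of essential singularities, \textit{Pacific J.~Math.} \textbf{56} (1975), 429--453.

\bibitem{Levin}
Levin B.Ya., Lectures on entire functions, \textit{Translations of Mathematical Monographs}, Vol.~150, Amer. Math. Soc., Providence, RI, 1996.

\bibitem{Lub85}
Lubinsky D.S., Pad\'e tables of a class of entire functions, \textit{Proc. Amer. Math. Soc.} \textbf{94} (1985), 399--405.

\bibitem{Lub03}
Lubinsky D.S., Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture, \textit{Ann. of Math.} \textbf{157} (2003), 847--889.

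\bibitem{Lub14}
Lubinsky D.S., Reflections on the Baker--Gammel--Wills (Pad\'e) conjecture, in Analytic Number Theory, Approximation Theory, and Special Functions, Springer, New York, 2014, 561--571.

\bibitem{Lub19}
Lubinsky D.S., On uniform convergence of diagonal multipoint Pad\'e approximants for entire functions, \textit{Constr. Approx.} \textbf{49} (2019), 149--174.

\bibitem{Moser}
Moser J., Finitely many mass points on the line under the influence of an exponential potential -- an integrable system, in Dynamical Systems, Theory and Applications, \textit{Lecture Notes in Phys.}, Vol.~38, Springer, Berlin, 1975, 467--497.

\bibitem{Nuttall}
Nuttall J., The convergence of Pad\'e approximants of meromorphic functions, \textit{J.~Math. Anal. Appl.} \textbf{31} (1970), 147--153.

\bibitem{Pommerenke}
Pommerenke Ch., Pad\'e approximants and convergence in capacity, \textit{J.~Math. Anal. Appl.} \textbf{41} (1973), 775--780.

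\bibitem{SZ}
Spiridonov V., Zhedanov A., Discrete Darboux transformations, the discrete-time Toda lattice, and the Askey--Wilson polynomials, \textit{Methods Appl. Anal.} \textbf{2} (1995), 369--398.

\bibitem{Wallin}
Wallin H., The convergence of Pad\'e approximants and the size of the power series coefficients, \textit{Applicable Anal.} \textbf{4} (1974), 235--251.

\end{thebibliography}

\end{document}
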